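# Codes beating the Gilbert–Varshamov bound from one Taylor coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Narayanan and Weidner constructed codes that beat the Gilbert–Varshamov bound and can be encoded in time $O(N^{\omega/2})$ after precomputation, where $\omega$ is the matrix multiplication exponent. We give a short proof of their theorem, including its decoding claims, using a different code. A message is the coefficient list of a polynomial in the coordinates of the Garcia–Stichtenoth curve. Its codeword records one Taylor coefficient of that polynomial at each point. The distance bound follows because the Cartier operator divides pole orders. No Riemann–Roch basis is computed and no matrices are multiplied. The result is also stronger: there is no precomputation, encoding takes time $O(N\log^3N)$, and decoding takes expected time $\tilde O(N^2)$.

## 1. Introduction

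Throughout, $q$ is a fixed prime power, $Q=q^2$ and $\mathbb F=\mathbb F_Q$. Time is counted in operations in $\mathbb F$, and $\tilde O$ hides logarithmic factors.

### Previous results

Tsfasman, Vlăduţ and Zink [TVZ] obtained codes whose rate $R$ and relative distance $\delta$ satisfy $R+\delta\ge 1-1/(q-1)$ asymptotically. Garcia and Stichtenoth [GS] gave explicit curves attaining this bound. Shum et al. [SAKSD] compute generator matrices for the resulting codes in time $O(N^3\log^3N)$, after which encoding is quadratic. Narayanan and Weidner broke the quadratic barrier.

**Theorem A** ([NW, Theorem 1.1]). *Let $\gamma=(2q+1)/(q^2-q)$ and $0<R<1-\gamma$. There are codes over $\mathbb F$ of increasing length $N$ and rate $R$, with $R+\delta\ge1-\gamma$, that have the following properties.*

1. *A representation of size $O(N)$ can be precomputed deterministically in time $O(N^{3/2}\log^3N)$.*
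2. *Encoding takes deterministic time $O(N^{\omega/2})$.*
3. *A Las Vegas algorithm decodes close to half the designed distance in expected time $O(N^{1+\omega/2}\log^2N)$. For dimension $K$ the radius is $\frac12(N-K-1-4\gamma N)$, as specified in [NW, Theorem 6.1].*
4. *In the same expected time, a Las Vegas algorithm list decodes $N\bigl(1-\sqrt{2(R+2\gamma)}-\gamma\bigr)$ errors with list size at most $\sqrt{2(q-1)/(2+R(q-1))}$. It uses further preprocessing of time $O(N^\omega)$ and space $O(N^2)$.*

For $q\ge19$ this beats the Gilbert–Varshamov bound on an interval of rates. We read the statement with two usual conventions. The dimension is $RN$ rounded to an integer. The symbol $\omega$ denotes any achievable matrix multiplication exponent greater than $2$; if it denotes the infimum, the bounds carry a factor $N^{o(1)}$.

I know of no other proof of Theorem A. Later quasi-linear encoders [BRS, LLMWX], and the decoders built on them [Li], treat plane curves and towers such as the Hermitian tower, where the alphabet must grow with the length.

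### The new result

**Theorem B.** *Fix real numbers $\gamma>2/(q-1)$ and $0<R<1-\gamma$. For every sufficiently large $n$ there is a linear code over $\mathbb F$ of length $N=(q^2-q)q^n$, dimension $K=\lceil RN\rceil$ and relative distance $\delta>1-R-\gamma$. It has the following algorithms, which need no precomputation.*

**(a)** *A deterministic encoder runs in time $O(N\log^3N)$.*

**(b)** *For each fixed integer $\ell\ge1$, put*
$$\tau_\ell=1-\frac1{\ell+1}-\frac\ell2(R+2\gamma)-\gamma .$$
*At most $\ell$ codewords lie within distance $\tau_\ell N$ of any given word. A Las Vegas algorithm finds their messages in expected time $\tilde O(N^2)$.*

**Theorem B implies Theorem A.** Take $\gamma=(2q+1)/(q^2-q)$, which exceeds $2/(q-1)$. All the time and storage bounds follow at once. For item 3 take $\ell=1$, so that $\tau_1=(1-R-4\gamma)/2$.

For item 4 put $\sigma=R+2\gamma<2$ and $\ell=\lfloor\sqrt{2/\sigma}\rfloor\geq 1$. Both $1/(\ell+1)$ and $\ell\sigma/2$ are at most $\sqrt{\sigma/2}$, so $\tau_\ell\ge1-\sqrt{2\sigma}-\gamma$. Since $\sigma>R+2/(q-1)$, the number $\ell$ obeys the required list size bound. ∎

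### The idea, and what it removes

Like [NW], we seek one function of each pole order at a point $P_\infty$, with few poles elsewhere. The monomials in the coordinates of the curve realize every pole order and are easy to evaluate. However, their other poles are only bounded by a divisor of degree $O(N\log N)$, which is too large by a logarithmic factor.

The iterated Cartier operator divides pole orders by any chosen power $s$ of $Q$. Evaluating its output at a point only requires reading one Taylor coefficient. We therefore apply it to the monomials, with $s$ of order $\log N$. This is the new step.

The proof in [NW] uses the following tools, none of which is needed here:

- the classification of the ramified places of the tower [AKSS], and a calculation of the poles of shifted functions;
- the existence of regular functions of all large pole orders, and the algorithm of [SAKSD] that computes them;
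- fast matrix multiplication;
- for list decoding, a place of large degree, fast factoring over its residue field, and a precomputed lifting matrix.

Several ideas below are borrowed. Pole contraction by the Cartier operator is classical, and I was guided by its use on automatic sequences by Speyer and Bridy [Br]. Evaluating one variable at a time is standard [BRS, LLMWX]. As in [NW], the decoder combines the interpolation method of [Su, SW] with Wiedemann's solver. Its root finder is a version of the Roth–Ruckenstein method [RR].

### Results used without proof

We use basic facts on valuations, divisors and differentials [St], and quasi-linear arithmetic on truncated power series [GG]. Beyond these we cite three results.

**Genus bound** [GS]. The function field defined by (1) below has genus $g<q^{n+1}$.

**Cartier operator** ([Ca]; see [Br, §3.1]). Let $F$ be a function field in one variable over a finite field of characteristic $p$, and let $t$ be a separating element. Every differential is uniquely $\sum_{i=0}^{p-1}u_i^pt^i\,dt$ with $u_i\in F$. The map sending it to $u_{p-1}\,dt$ does not depend on $t$.

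**Wiedemann's algorithm** [Wi]. Suppose a singular $m\times m$ matrix over $\mathbb F$ can be applied to a vector in time $W\ge m$. Then a Las Vegas algorithm finds a nonzero kernel vector in expected time $\tilde O(mW)$.

## 2. The curve

This section derives the elementary facts we need about the tower. Let $n\geq1$ and $F=\mathbb F(x_0,\dots,x_n)$, where $x_0$ is transcendental and
$$(x_{i+1}^q+x_{i+1})(x_i^{-q}+x_i^{-1})=1\qquad(0\le i<n).\tag{1}$$
Equivalently, $x_{i+1}^q+x_{i+1}=\varphi(x_i)$, where $\varphi(X)=X^q/(X^{q-1}+1)$.

Each of $x_i,x_{i+1}$ has degree at most $q$ over the field generated by the other. So the zero and pole divisors of every $x_i$ have degree $[F:\mathbb F(x_i)]\le q^n$. For the valuation $v$ of any place, (1) gives
$$v(x_i)<0\ \Rightarrow\ v(x_i)=q\,v(x_{i+1}),\qquad v(x_{i+1})>0\ \Rightarrow\ v(x_{i+1})=q\,v(x_i).\tag{2}$$

**The place at infinity.** By (2), any pole of $x_0$ has order at least $q^n$. Hence $[F:\mathbb F(x_0)]=q^n$, and $x_0$ has a single pole $P_\infty$. This place has degree one and local parameter $z=1/x_n$. Differentiating (1) gives $dx_i=(1+x_i^{1-q})^2\,dx_{i+1}$. Thus at $P_\infty$,
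$$x_i=z^{-q^{n-i}}(1+O(z)),\qquad \frac{dx_0}{dz}=-z^{-2}\prod_{i<n}(1+x_i^{1-q})^2=-z^{-2}(1+O(z)).\tag{3}$$

**The evaluation places.** Let $S=\{\alpha\in\mathbb F:\alpha^q+\alpha\ne0\}$, a set of size $q^2-q$. For $\alpha\in S$ we have $\varphi(\alpha)=\alpha^{q+1}/(\alpha^q+\alpha)\in\mathbb F_q^\times$. So the trace equation $\beta^q+\beta=\varphi(\alpha)$ has $q$ solutions, all in $S$. There are therefore $N=(q^2-q)q^n$ solutions $(\alpha_0,\dots,\alpha_n)\in S^{n+1}$ of (1).

If $w$ is a power series without constant term, the unique such series $u$ with $u^q+u=w$ is
$$\lambda(w)=w-w^q+w^{q^2}-\cdots.$$
Hence each of the $N$ solutions lifts to a solution of (1) in $\mathbb F[[t]]$:
$$x_0=\alpha_0+t,\qquad x_{i+1}=\alpha_{i+1}+\lambda\bigl(\varphi(x_i)-\varphi(\alpha_i)\bigr).\tag{4}$$
Every step of the tower has degree $q$, so (4) defines an embedding $F\to\mathbb F((t))$. We obtain $N$ distinct places of degree one, each with local parameter $t=x_0-\alpha_0$. Call them the *evaluation places*.

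**Lemma 1.** *The places at which some $x_i$ has a pole have total degree $O(\sqrt N)$.*

*Proof.* Put $m=\lceil n/2\rceil$. At such a place, let $j$ be the least index for which $x_j$ has a pole.

If $j\le m$, then by (2) the function $x_m$ has a pole of order at least $q^{n-m}$. These places have total degree at most $q^m$.

If $j>m$, then by (1) the function $x_{j-1}^{-q}+x_{j-1}^{-1}$ vanishes. Multiplying by $x_{j-1}^{q+1}$, which is regular there, shows that $x_{j-1}^q+x_{j-1}$ vanishes. By (1) again, $x_{j-2}$ vanishes. By (2), $x_{m-1}$ then has a zero of order at least $q^{m-1}$. These places have total degree at most $q^{n-m+1}$. ∎

## 3. The code

Put $\varepsilon=\gamma-2/(q-1)>0$. Let $s$ be the least power of $Q$ with $s\ge n/\varepsilon$, so that $s=O(\log N)$.

Let $\mathcal C$ be the Cartier operator iterated $\log_ps$ times. Any local parameter $t$ at any place is separating, so the definition gives
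$$\mathcal C\Bigl(\sum_i c_it^i\,dt\Bigr)=\sum_i c_{si+s-1}^{1/s}\,t^i\,dt.\tag{5}$$
Since $c^{1/s}=c$ for $c\in\mathbb F$, the map $\mathcal C$ is $\mathbb F$-linear. By (5), it takes a pole of order at most $e$ to a pole of order at most $\lceil e/s\rceil$, for every $e\ge0$.

Write each integer $w\ge0$ uniquely as $w=\sum_{i=0}^ne_iq^{n-i}$, with $e_0\ge0$ and $0\le e_1,\dots,e_n<q$. Define
$$\mu_w=x_0^{e_0}x_1^{e_1}\cdots x_n^{e_n},\qquad f_r=\frac{\mathcal C(\mu_{sr+s-1}\,dx_0)}{dx_0}\in F\quad(r\ge0).$$
As usual, $\mathcal L(D)$ is the space of functions $f$ with $(f)+D\ge0$, together with $0$.

**Proposition 2.** *We have $f_r=z^{-r}(1+O(z))$ at $P_\infty$. For large $n$ there is an effective divisor $G$ of degree at most $\gamma N$, containing no evaluation place, such that $f_r\in\mathcal L(G+rP_\infty)$ for all $r\geq 0$.*

*Proof.* By (3), the leading term of $\mu_{sr+s-1}\,dx_0$ at $P_\infty$ is $-z^{s(-r-2)+s-1}\,dz$. By (5), its image under $\mathcal C$ has leading term $-z^{-r-2}\,dz$. Dividing by $dx_0$ gives the first claim.

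The differential $dx_0$ has a double pole at $P_\infty$ and no other pole. Its zero divisor $Z$ therefore has degree $2g$. Put
$$E=(q-1)\sum_{i=1}^n(x_i)_\infty,\qquad G=Z+\lceil E/s\rceil,$$
where $(x_i)_\infty$ is the pole divisor of $x_i$, and each coefficient of $E/s$ is rounded up.

Away from $P_\infty$, the poles of every $\mu_w\,dx_0$ are bounded by $E$. So those of its image under $\mathcal C$ are bounded by $\lceil E/s\rceil$, and those of $f_r$ by $G$. Thus $f_r\in\mathcal L(G+rP_\infty)$. At an evaluation place all the $x_i$ are regular and $dx_0=dt$, so that place does not occur in $G$.

Finally, $\deg E\le n(q-1)q^n=nN/q$. By Lemma 1, rounding adds $O(\sqrt N)$ to the degree. For large $n$, the genus bound gives
$$\deg G\le 2g+\frac{nN}{qs}+O(\sqrt N)\le\frac{2N}{q-1}+\frac{\varepsilon N}{q}+O(\sqrt N)\le\gamma N.\qquad∎$$

Let $V_d$ be the span of $f_0,\dots,f_{d-1}$, with $V_d=0$ for $d\le0$. The $f_r$ are linearly independent, because their valuations at $P_\infty$ are distinct.

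**Definition.** The codeword of a message $(c_0,\dots,c_{K-1})\in\mathbb F^K$ is the list of values of $f=\sum_r c_rf_r$ at the evaluation places.

A nonzero $f\in V_K$ lies in $\mathcal L(G+(K-1)P_\infty)$. It therefore vanishes at no more than $\deg G+K-1<(\gamma+R)N<N$ evaluation places. Hence the code has dimension $K$ and relative distance greater than $1-R-\gamma$. It is specified by the three integers $n,s,K$.

## 4. Encoding

We show how to evaluate any $f=\sum_{r<N}c_rf_r\in V_N$. Put $h=\sum_{r<N}c_r\mu_{sr+s-1}$, so that $f\,dx_0=\mathcal C(h\,dx_0)$. At an evaluation place $P$ we have $dx_0=dt$, so (5) gives
$$f(P)=\text{the coefficient of }t^{s-1}\text{ in the expansion of }h\text{ at }P.$$
It is therefore enough to substitute the series (4) into $h$, working in the ring $B=\mathbb F[t]/(t^s)$. Regard $h$ as a formal polynomial. It has at most $N$ terms, degree $O(s)$ in $x_0$, and degree less than $q$ in each other variable.

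Substitute one variable at a time. At stage $i=0,\dots,n$ there are $(q^2-q)q^i$ initial segments $(\alpha_0,\dots,\alpha_i)$. For each of them we compute the polynomial in $x_{i+1},\dots,x_n$ that remains after substituting for $x_0,\dots,x_i$. It has $q^{n-i}$ coefficients in $B$.

Stage $0$ takes $O(N)$ operations in $B$, term by term, after listing the $O(s)$ powers of each $\alpha_0+t$. At each later stage, Horner's rule produces each new coefficient from $q$ old ones. There are $N$ new coefficients in all, so this also takes $O(N)$ operations. Computing the series (4) takes $O(\log s)$ operations for each of the $O(N)$ initial segments.

The total is $O(nN)$ operations in $B$. Each costs $O(s^2)$ by schoolbook arithmetic, so the time is $O(N\log^3N)$. This proves Theorem B(a).

## 5. Decoding

Fix $\ell$, and assume $\tau_\ell\ge0$, since otherwise there is nothing to prove. Given a word $(y_P)$, we want every $f\in V_K$ with $f(P)=y_P$ at $A=N-\lfloor\tau_\ell N\rfloor$ or more evaluation places.

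### Interpolation

For $0\le j\le\ell$ put $d_j=A-(\ell+1)\lfloor\gamma N\rfloor-j(K-1)$, so $d_j\le N$. Since $K-1<RN$,
$$\sum_{j=0}^\ell\dim V_{d_j}\ \ge\ \sum_{j=0}^\ell d_j\ >\ (\ell+1)\Bigl(1-\tau_\ell-(\ell+1)\gamma-\frac{\ell R}2\Bigr)N=N.$$
So there are $u_j\in V_{d_j}$, not all zero, that satisfy the $N$ linear equations $\sum_ju_j(P)\,y_P^j=0$.

By Section 4, the matrix of this system can be applied to a vector in time $\tilde O(N)$. Pad it with zero rows to make it square. Wiedemann's algorithm then finds such $u_j$, written in the basis $(f_r)$, in expected time $\tilde O(N^2)$.

Let $H(T)=\sum_ju_jT^j$. For $f\in V_K$, Proposition 2 gives
$$H(f)\in\mathcal L\bigl((\ell+1)G+(d_0-1)P_\infty\bigr),$$
and this divisor has degree less than $A$. If $f$ agrees with $y$ at $A$ places, then $H(f)$ vanishes at them, so $H(f)=0$. Every wanted $f$ is thus a root of the nonzero polynomial $H$. In particular there are at most $\ell$ of them.

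### Finding the roots

We determine the coefficients of $f$ from the top down. Write $H=u\prod_i(T-\theta_i)$ over a splitting field, and extend the valuation $v$ of $P_\infty$ to that field. The $\theta_i$ are used only in the analysis.

For $0\le r<K$, call $a\in\operatorname{span}(f_r,\dots,f_{K-1})$ an *$r$-prefix* if $v(a-\theta_i)>-r$ for some $i$. Since $v(f_j)=-j$, the following hold.

- There are at most $\ell$ $r$-prefixes. Indeed, a nonzero element of this span has valuation at most $-r$, so each $\theta_i$ accounts for at most one.
- If $r<K-1$, deleting the $f_r$ term of an $r$-prefix leaves an $(r+1)$-prefix.
- Every root of $H$ in $V_K$ is a $0$-prefix.

Start with the list $\{0\}$. For $r=K-1,\dots,0$, form all $a+cf_r$ with $a$ in the list and $c\in\mathbb F$, and keep only the $r$-prefixes. At the end, encode the survivors and output those that agree with $y$ in at least $A$ places. This makes at most $Q\ell K=O(N)$ prefix tests.

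**The prefix test.** Write $H(a+z^{-r}T)=\sum_jb_jT^j$. By Gauss's lemma,
$$\min_jv(b_j)=v(u)+\sum_i\min\{v(a-\theta_i),-r\},\qquad\text{while}\qquad v(b_0)=v(u)+\sum_iv(a-\theta_i).$$
So $a$ is an $r$-prefix exactly when $v(b_0)>\min_jv(b_j)$.

The minimum is at most $v(u)$, and $v(u)\le0$ because $0\ne u\in V_N$. The test therefore needs the Laurent series $b_j$ only modulo $z\mathbb F[[z]]$. Each $b_j$ is a sum of $O(1)$ products of at most $\ell+1$ factors from $u_0,\dots,u_\ell,a,z^{-r}$. These factors have pole order less than $N$, so it suffices to know them modulo $z^{\ell N}\mathbb F[[z]]$. Given these expansions, one test takes time $\tilde O(N)$.

**The expansions.** It is enough to find the first $M=(\ell+1)N$ coefficients of each $f_r$ with $r<N$, counted from its leading term. Equation (1) gives
$$x_n^{-1}=z,\qquad x_i^{-1}=\lambda\bigl(\varphi(x_{i+1}^{-1})\bigr).$$
Running this recursion in $\mathbb F[z]/(z^{sM+q^n})$ yields the first $sM$ coefficients of every $x_i$. The product in (3) yields those of $dx_0/dz$.

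For each $r$, a further $O(\log N)$ series multiplications give the first $sM$ coefficients of $\mu_{sr+s-1}\,dx_0/dz$. Formula (5) and one division then give the first $M$ coefficients of $f_r$. This costs $\tilde O(N)$ for each $r$. The $u_j$ are expanded once, in time $O(N^2)$. The expansion of each candidate $a+cf_r$ is obtained from that of $a$ in time $O(N)$.

The whole decoder therefore runs in expected time $\tilde O(N^2)$, and its output is always correct. This proves Theorem B(b), and with it Theorem A. ∎

## References

[AKSS] I. Aleshnikov, P. V. Kumar, K. W. Shum, H. Stichtenoth, *On the splitting of places in a tower of function fields meeting the Drinfeld–Vlăduţ bound*, IEEE Trans. Inform. Theory 47 (2001).

[Br] A. Bridy, *Automatic sequences and curves over finite fields*, Algebra & Number Theory 11 (2017); arXiv:1604.08241.

[BRS] P. Beelen, J. Rosenkilde, G. Solomatov, *Fast encoding of AG codes over $C_{ab}$ curves*, IEEE Trans. Inform. Theory 67 (2021); arXiv:2003.13333.

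[Ca] P. Cartier, *Une nouvelle opération sur les formes différentielles*, C. R. Acad. Sci. Paris 244 (1957).

[GG] J. von zur Gathen, J. Gerhard, *Modern Computer Algebra*, 3rd ed., Cambridge University Press, 2013, Chapters 8–9.

[GS] A. Garcia, H. Stichtenoth, *On the asymptotic behaviour of some towers of function fields over finite fields*, J. Number Theory 61 (1996).

[Li] M. Li, *Error sensitive decoding of AG codes*, arXiv:2612.03143.

[LLMWX] S. Li, S. Liu, L. Ma, Y. Wan, C. Xing, *Encoding of algebraic geometry codes with quasi-linear complexity $O(N\log N)$*, arXiv:2407.04618.

[NW] A. K. Narayanan, M. Weidner, *Subquadratic time encodable codes beating the Gilbert–Varshamov bound*, IEEE Trans. Inform. Theory 65 (2019); arXiv:1712.10052. Theorem numbers refer to the arXiv version.

[RR] R. M. Roth, G. Ruckenstein, *Efficient decoding of Reed–Solomon codes beyond half the minimum distance*, IEEE Trans. Inform. Theory 46 (2000).

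[SAKSD] K. W. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar, *A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound*, IEEE Trans. Inform. Theory 47 (2001).

[St] H. Stichtenoth, *Algebraic Function Fields and Codes*, 2nd ed., Springer, 2009.

[Su] M. Sudan, *Decoding of Reed Solomon codes beyond the error-correction bound*, J. Complexity 13 (1997).

[SW] M. A. Shokrollahi, H. Wasserman, *List decoding of algebraic-geometric codes*, IEEE Trans. Inform. Theory 45 (1999).

[TVZ] M. A. Tsfasman, S. G. Vlăduţ, Th. Zink, *Modular curves, Shimura curves, and Goppa codes, better than Varshamov–Gilbert bound*, Math. Nachr. 109 (1982).

[Wi] D. H. Wiedemann, *Solving sparse linear equations over finite fields*, IEEE Trans. Inform. Theory 32 (1986).
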